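\documentclass[english,11pt]{amsart}

\usepackage{babel}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Locus}{\operatorname{Locus}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{nr}[thm]{}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}
\title{On the Picard number of subvarieties of Fano manifolds}
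\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Fano manifold and let $Z\subset X$ be a subvariety of codimension $k$, whose curves span a subspace of codimension $r>0$ in $\N(X)$. We show that the missing classes are supplied by a connected curve with rational components, which meets $Z$ and has anticanonical degree at most $k+r$. We prove a similar statement for divisors which are nef on $Z$.

\noindent We deduce the sharp inequality $r(\iota_X-1)\leq k$, where $\iota_X$ is the pseudo-index, and we classify the cases of equality.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a Fano manifold of dimension $n$, that is, a smooth complex projective variety with ample anticanonical divisor. Let $Z\subseteq X$ be an irreducible closed subvariety. The curves contained in $Z$ span a subspace $\N(Z,X)$ of the space $\N(X)$ of numerical classes of real one-cycles, and we set
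\[
\delta(Z):=\codim\N(Z,X).
\]
This is the dimension of the space of divisor classes on $X$ which are numerically trivial on $Z$. In particular the Picard numbers satisfy $\rho_X-\rho_Z\leq\delta(Z)$. We assume nothing on the singularities or on the normal bundle of $Z$, so the classical theorems of Lefschetz type do not apply.

The problem we consider is to bound $\delta(Z)$ in terms of the codimension of $Z$, independently of $n$. The answer depends on the pseudo-index $\iota_X$, the least anticanonical degree of a rational curve in $X$. It is known in the two extreme cases. The case of divisors is due to C.~Casagrande:

\begin{thm}\label{div}\cite{cas12}
Let $D$ be a prime divisor in a Fano manifold $X$. Then $\delta(D)\leq 8$. If $\iota_X\geq 2$, then $\delta(D)\leq 1$, and equality implies that $\iota_X=2$ and that $X$ has a smooth fibration with fiber $\pr^1$.
\end{thm}

The maximum of $\delta(D)$ is called the Lefschetz defect of $X$; see \cite{cas22,crs,cas26} for later developments.

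When $Z$ is a point we have $\delta(Z)=\rho_X$. The expected bound was the generalized Mukai conjecture of Bonavero, Casagrande, Debarre and Druel \cite{bcdd}. After many partial results, among them \cite{wis90,bcdd,aco}, it was recently proved by means of Gromov--Witten invariants (see also \cite{li} for a refinement):

\begin{thm}\label{mukai}\cite[Theorem 1.1]{oai}
Every Fano manifold $X$ of dimension $n$ satisfies $\rho_X(\iota_X-1)\leq n$, with equality if and only if $X\cong(\pr^{\iota_X-1})^{\rho_X}$.
\end{thm}

Here we treat subvarieties of any codimension. Our main result holds for every Fano manifold:

\begin{thm}\label{main}
Let $X$ be a Fano manifold and let $Z\subset X$ be a subvariety of codimension $k$, with $r:=\delta(Z)>0$. Then there exist rational curves $C_1,\ldots,C_s\subseteq X$, whose union is connected and meets $Z$, such that
\[
\N(X)=\N(Z,X)+\R[C_1]+\cdots+\R[C_s]\quad\text{and}\quad\sum_{i=1}^s(-K_X\cdot C_i)\leq k+r.
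\]
\end{thm}

It leads to the optimal solution of the problem whenever $\iota_X\geq 2$:

\begin{thm}\label{ineq}
Let $X$ be a Fano manifold and let $Z\subsetneq X$ be a subvariety. Then
\[
\delta(Z)\,(\iota_X-1)\leq\codim Z.
\]
Equality holds if and only if there is a smooth contraction $\varphi\colon X\to Y$, with all fibers isomorphic to $(\pr^{\iota_X-1})^{\delta(Z)}$, such that $\varphi_{|Z}\colon Z\to Y$ is finite and surjective.
\end{thm}

For instance, $\rho_X\leq\rho_Z$ for every subvariety of codimension at most $\iota_X-2$. Taking for $Z$ a component of a fiber of a morphism, we get:

\begin{cor}\label{cor}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\item If $X\to Y$ is a surjective morphism onto a projective variety, then every fiber has dimension at most $n-\rho_Y(\iota_X-1)$. In particular
\[
\rho_Y(\iota_X-1)\leq\dim Y.
\]
\item If $R$ is an extremal ray of $X$, of length $\ell(R)$, then
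\[
\ell(R)-1+(\rho_X-1)(\iota_X-1)\leq\dim\Locus(R).
\]
\end{enumerate}
\end{cor}

The second statement strengthens the inequality $\ell(R)+\iota_X\leq\dim\Locus(R)+2$, proved by Andreatta and Occhetta \cite{ao} for $\rho_X\geq 2$.

The same method applies to divisors which are nef on $Z$, rather than numerically trivial:

\begin{thm}\label{cone}
Let $X$ be a Fano manifold, $Z\subset X$ a subvariety of codimension $k$, and $D$ a $\Q$-divisor on $X$ which is nef on $Z$. Suppose that $D$ has negative degree on some free rational curve. Then there is a connected curve with rational components, meeting $Z$ and of anticanonical degree at most $k+1$, with a component on which $D$ has negative degree.

In particular, if $k\leq\iota_X-2$, the closed cone spanned in $\N(X)$ by the curves of $Z$ contains the class of every free rational curve of $X$.
\end{thm}

We do not solve the problem when $\iota_X=1$. In that case Theorem \ref{main} shows that all but at most $k$ of the missing classes come from curves of anticanonical degree one, but it does not bound their number; see Remark \ref{one}.

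Our proofs use neither Theorem \ref{div} nor Theorem \ref{mukai}, and no virtual classes. We degenerate maps $\pr^1\to X$ of large degree which send $0$ into $Z$. Producing short curves from degenerations of long ones is the principle of Mori's bend-and-break; it has recently been applied to very free curves in \cite{fjlr}. We count dimensions in the space of quasi-maps of Drinfeld and Givental \cite{giv}, which remembers only the position and the class of the curves that break off. In this way their deformations, which may be obstructed, play no role. The analysis of the equality case follows the approach through unsplit families of \cite{bcdd,aco,bcd,fuj}.
\medskip

Section 1 is independent of Fano manifolds. We show there that $r$ independent numerical relations, supported on a normal crossing divisor, force the existence of a stratum of codimension $r$ which is not contracted. In Section 2 we recall some facts on rational curves, and we compare stable maps with quasi-maps. Section 3 contains the construction of a suitable family of stable maps and the proof of Theorem \ref{main}. In Section 4 we prove the other statements and give some examples.

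\medskip

\noindent\textbf{Notation and terminology}

\medskip
\noindent Varieties are complex and irreducible, and subvarieties are closed.\\
For a projective variety $X$, $\Nu(X)_{\Q}$ is the space of numerical classes of $\Q$-Cartier $\Q$-divisors, and $\equiv$ is numerical equivalence. If $X$ is a Fano manifold, $\Nu(X)_\Q=\operatorname{Pic}(X)\otimes\Q$.\\
A \textit{contraction} is a surjective morphism with connected fibers between normal projective varieties.\\
On a Fano manifold, the \textit{degree} of a curve, or of a map from a curve, is its anticanonical degree.\\
For an extremal ray $R$, $\Locus(R)$ is the union of the curves with class in $R$, and $\ell(R)$ is the least degree of a rational curve with class in $R$.\\
A morphism $f\colon\pr^1\to X$ is \textit{free} if $f^*T_X$ is globally generated, and \textit{very free} if $f^*T_X$ is ample.\\
A morphism is \textit{generically finite} on a variety $G$ if the image of $G$ has dimension $\dim G$.\\
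If $V$ is a vector space, $\pr(V)$ is the space of lines in $V$.

\section{A result on normal crossing divisors}

We will use the negativity lemma in the following form.

\begin{lem}\label{neg}
Let $\pi\colon G\to P$ be a proper morphism of varieties, with $G$ normal and $\pi$ generically finite. Let $B$ be a $\Q$-Cartier $\Q$-divisor on $G$ such that $-B$ is $\pi$-nef. Let $S$ be the union of the sets $\pi(D)$, where $D$ runs over the components of $B$ with negative coefficient on which $\pi$ is generically finite. Then $B$ is effective on $G\smallsetminus\pi^{-1}(S)$.
\end{lem}

\begin{proof}
Apply \cite[Lemma 3.39]{km}, over $P\smallsetminus S$, to the birational part of the Stein factorization of $\pi$.
\end{proof}

\begin{pro}\label{stratum}
Let $\pi\colon G\to P$ be a generically finite morphism of smooth projective varieties, and let $\sum_i\Delta_i$ be a simple normal crossing divisor on $G$. Let $L$ be a $\Q$-vector space of dimension $r$, with linear maps
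\[
L\ni x\mapsto h_x\in\Nu(P)_\Q\qquad\text{and}\qquad L\ni x\mapsto B_x=\sum_ib_i(x)\Delta_i
\]
such that $\pi^*h_x\equiv B_x$. Let $T=(\pr^m)^{\rho}$, with $m\geq r$, and let $\tau\colon T\to P$ be a morphism such that $\tau(T)\subseteq\pi(G)$ and $\tau^*h_x\not\equiv0$ for every $x\neq0$.

Then there is a subvariety $G_r\subseteq G$ of codimension $r$ such that:
\begin{enumerate}
\item $\pi$ is generically finite on $G_r$;
\item $\pi(G_r)$ meets $\tau(T)$;
\item the linear forms $b_i$ with $G_r\subseteq\Delta_i$ span $L^*$.
\end{enumerate}
\end{pro}

\begin{proof}
For $j=0,\ldots,r$ we construct a component $G_j$ of an intersection $\Delta_{i_1}\cap\cdots\cap\Delta_{i_j}$, and a subvariety $T_j\subseteq T$ of codimension at most $j$, such that:
\begin{itemize}
\item $b_{i_1},\ldots,b_{i_j}$ are linearly independent;
\item $\pi$ is generically finite on $G_j$;
\item $\tau(T_j)\subseteq\pi(G_j)$.
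\end{itemize}
The case $j=r$ gives the statement. We start with $G_0=G$ and $T_0=T$.

Suppose that $j<r$, and choose $x\neq0$ with $b_{i_1}(x)=\cdots=b_{i_j}(x)=0$. The variety $G_j$ is smooth and is not contained in $\Supp B_x$. The components of $B:=(B_x)_{|G_j}$ are the components of the intersections $\Delta_i\cap G_j$ with $b_i(x)\neq0$. Let $S$ be the union of the images of those components on which $\pi$ is generically finite. Since $B\equiv(\pi^*h_x)_{|G_j}$, Lemma \ref{neg} applies to both $B$ and $-B$, and gives
\begin{equation}\label{supp}
\Supp B\subseteq\pi^{-1}(S).
\end{equation}

We claim that $S':=T_j\cap\tau^{-1}(S)$ has a component of codimension at most one in $T_j$. Assume the contrary. Let $(a_1,\ldots,a_\rho)$ be the multidegree of $\tau^*h_x$, and choose $l$ with $a_l\neq0$. Consider on $T_j$ the projection which forgets the $l$-th factor, and let $F\subseteq\pr^m$ be a component of the fiber over a general point of its image. Then $\dim F\geq m-j\geq1$, and $F\cap S'$ is empty or has codimension at least two in $F$. Cutting $F$ with general hyperplanes, we find a complete irreducible curve $C\subseteq F$ disjoint from $S'$. We have
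\[
\tau^*h_x\cdot C=a_l\deg C\neq0,
\]
so $\tau(C)$ is a curve, contained in $\pi(G_j)\smallsetminus S$. Let $C'\subseteq G_j$ be an irreducible curve mapping onto $\tau(C)$. Then $B\cdot C'=\pi^*h_x\cdot C'\neq0$, whereas $C'$ is disjoint from $\Supp B$ by \eqref{supp}. This proves the claim.

Let $T_{j+1}$ be a component of $S'$ as in the claim. Being irreducible, $\tau(T_{j+1})$ is contained in $\pi(G_{j+1})$ for some component $G_{j+1}$ of $B$ on which $\pi$ is generically finite. This is a component of $\Delta_{i_{j+1}}\cap G_j$, for an index with $b_{i_{j+1}}(x)\neq0$. By the choice of $x$, the form $b_{i_{j+1}}$ is independent of the previous ones.
\end{proof}

\section{Preliminary results}

From now on $X$ is a Fano manifold of dimension $n\geq1$. We write $\rho=\rho_X$ and $\iota=\iota_X$.

\subsection{Free curves}

\begin{lem}\label{free}
The following hold.
\begin{enumerate}
\item For every $d$ there is a dense open subset $X_d\subseteq X$ such that every morphism $\pr^1\to X$ of degree at most $d$, whose image meets $X_d$, is free.
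\item The free morphisms $\pr^1\to X$ of degree $d$ form a smooth scheme of pure dimension $d+n$, on which $f\mapsto f(0)$ is a smooth morphism to $X$.
\item Any two points of $X$ lie on a very free rational curve.
\item The classes of free rational curves span $\N(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2) see \cite[II.1.7, II.3.5, II.3.10 and II.3.11]{kol}. Since $X$ is rationally connected \cite{cam,kmm}, (3) follows from \cite[IV.3.9]{kol}.

By the cone theorem, $\N(X)$ is spanned by classes of rational curves. Given a rational curve $C$, attach sufficiently many very free curves at distinct points of its normalization. A subcomb, with teeth $R_1,\ldots,R_t$, can then be smoothed to a free rational curve \cite[II.7.9 and II.7.10]{kol}; see also \cite[\S2]{ghs}. Thus $[C]+\sum[R_i]$ and the $[R_i]$ are classes of free curves, and (4) follows.
\end{proof}

\subsection{Stable maps and quasi-maps}\label{graphs}

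Fix $\beta\in H_2(X,\mathbb{Z})$ and set $e:=-K_X\cdot\beta$. Let
\[
\M:=\overline{\M}_{0,1}\bigl(X\times\pr^1,(\beta,1)\bigr)
\]
be the stack of stable maps of genus zero with one marked point. It is a proper Deligne--Mumford stack with projective coarse moduli space \cite{fp}.

A point of $\M$ is given by a tree of smooth rational curves $C$, a smooth point $p\in C$, and morphisms $f\colon C\to X$ and $q\colon C\to\pr^1$, where $q$ has degree one. Exactly one component of $C$ is not contracted by $q$. We identify it with $\pr^1$, and we call the restriction $f_0\colon\pr^1\to X$ of $f$ the \textit{main component}. When the fiber $q^{-1}(t)$ is not a point, it is a connected curve, which we call the \textit{tail over $t$}. By stability no tail is contracted by $f$, so every tail has positive degree.

For a subvariety $Z\subseteq X$, let $\M_Z\subset\M$ be the closed substack defined by
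\[
f(p)\in Z,\qquad q(p)=0.
\]
If a point of $\M_Z$ has a tail over $0$, then $p$ lies on it. The image of this tail in $X$ meets $Z$ and contains $f_0(0)$.

Let $A$ be a very ample line bundle on $X$, and set
\[
P_A:=\pr\Bigl(\Hom\bigl(H^0(X,A),H^0(\pr^1,\ol(A\cdot\beta))\bigr)\Bigr).
\]

\begin{lem}\label{givental}\textup{(\cite[Main Lemma]{giv}, \cite[Lemma 2.6]{lly})}
There is a morphism $\pi_A\colon\M\to P_A$ which sends $(C,p,f,q)$ to the class of the linear map $\sigma\mapsto u\cdot f_0^*\sigma$. Here $u$ is a binary form whose order of vanishing at $t\in\pr^1$ is the degree of $f^*A$ on $q^{-1}(t)$.
\end{lem}

Fix very ample line bundles $A_1,\ldots,A_\rho$ forming a basis of $\Nu(X)_\Q$, and set
\[
P:=P_{A_1}\times\cdots\times P_{A_\rho},\qquad\pi:=(\pi_{A_1},\ldots,\pi_{A_\rho})\colon\M\to P.
\]
The image of a stable map under $\pi$ depends only on its main component and on the positions and classes of its tails. Conversely, it determines the main component. Let
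\[
\Nu(X)_\Q\ni x\mapsto h_x\in\Nu(P)_\Q
\]
be the linear map which sends $A_j$ to the pull-back of the hyperplane class of $P_{A_j}$.

In the rest of this subsection, $G$ is a smooth projective variety with a morphism $G\to\M_Z$, such that the stable map of a general point of $G$ has no tails. We still write $\pi$ for the induced morphism $G\to P$, and we denote by $\ev\colon G\to Z$ the evaluation at the marked point.

\begin{lem}\label{boundary}
There is a linear map $x\mapsto B_x$, from $\Nu(X)_\Q$ to the $\Q$-divisors on $G$, such that:
\begin{enumerate}
\item $\pi^*h_x\equiv\ev^*x+B_x$;
\item every point of $\Supp B_x$ has a tail over $0$;
\item if $g\in G$, and $x$ has non-negative degree on every component of the tail of $g$ over $0$, then $B_x$ is effective in a neighborhood of $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal{C}\to G$ be the family of curves, with the section $p\colon G\to\mathcal{C}$ and the morphisms $f\colon\mathcal{C}\to X$ and $\mu\colon\mathcal{C}\to G\times\pr^1$. Since this is a flat family of nodal curves over a smooth base, with smooth general fiber, $\mathcal{C}$ is a normal variety. The morphism $\mu$ is birational and its exceptional locus is the union of the tails.

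Let $A$ be a line bundle on $X$. As $G\times\pr^1$ is smooth, $f^*A$ extends uniquely from the open set where $\mu$ is an isomorphism to a line bundle on $G\times\pr^1$. This has the form $H_A\boxtimes\ol(A\cdot\beta)$, for a line bundle $H_A$ on $G$. Therefore
\begin{equation}\label{exc}
f^*A\cong\mu^*\bigl(H_A\boxtimes\ol(A\cdot\beta)\bigr)\otimes\ol_{\mathcal{C}}(-E_A),
\end{equation}
where $E_A$ is a $\mu$-exceptional Cartier divisor, additive in $A$. Define $E_x$ by linearity. The section $p(G)$ is not contained in the exceptional locus, so we can set $B_x:=p^*E_x$, and (2) is clear.

Suppose that $A$ is very ample. The sections of $A$ induce sections of $H_A\boxtimes\ol(A\cdot\beta)$, and on each line $\{g\}\times\pr^1$ these have only finitely many common zeros. Hence they define a morphism $G\to P_A$, under which $\ol(1)$ pulls back to $H_A$. This morphism agrees with $\pi_A$ where there are no tails, hence everywhere. Now $\mu(p(g))=(g,0)$, so restricting \eqref{exc} to $p(G)$ for $A=A_1,\ldots,A_\rho$ gives (1).

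Finally, let $\Sigma\subset G\times\pr^1$ be the set of points whose fiber under $\mu$ has a component of negative degree with respect to $f^*x$. This set is constructible. It is also stable under specialization, because such a component specializes to an effective cycle of the same degree. Thus $\Sigma$ is closed. Over the complement of $\Sigma$, the divisor $-E_x$ is $\mu$-nef by \eqref{exc}, so $E_x$ is effective there by Lemma \ref{neg}. The assumption of (3) says that $(g,0)\notin\Sigma$, and (3) follows.
\end{proof}

\begin{lem}\label{count}
Let $G'\subseteq G$ be a subvariety containing a point whose main component meets $X_e$. Let $d$ be the degree of the tail over $0$ of a general point of $G'$, with $d=0$ if there is none. Let $W\subseteq X$ be the closure of the set of points $f_0(0)$, where $f_0$ is the main component of a general point of $G'$. Then
\[
\dim\pi(G')\leq e+n-d-\codim W.
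\]
\end{lem}

\begin{proof}
The points of $f^{-1}(X_e)$ outside the exceptional locus of $\mu$ form an open subset of $\mathcal{C}$. Its image in $G$ is open by flatness, and consists of the points whose main component meets $X_e$. Hence the main component $f_0$ of a general point of $G'$ is free, by Lemma \ref{free}(1).

Suppose that a general point of $G'$ has $c$ tails over points other than $0$. Each has degree at least one, so $f_0$ has degree $e_0\leq e-d-c$. By Lemma \ref{free}(2), the free morphisms of degree $e_0$ which send $0$ into $W$ form a family of dimension at most $e_0+n-\codim W$. The positions of the tails depend on at most $c$ parameters, and there are finitely many possibilities for their classes. Hence
\[
\dim\pi(G')\leq e_0+n-\codim W+c\leq e+n-d-\codim W.\qedhere
\]
\end{proof}

\subsection{Curves of minimal degree}

By a \textit{minimal family} we mean an irreducible component $V$ of $\operatorname{RatCurves}^n(X)$ which parametrizes curves of degree $\iota$. There are finitely many of them. They are unsplit, that is proper, and $\dim V\geq n+\iota-3$ \cite[II.1.7, II.2 and IV.2]{kol}. We write $[V]$ for the class of their curves. For a closed subset $F\subseteq X$, let $\Locus(V)_F$ be the union of the curves of $V$ which meet $F$. It is closed.

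The next lemma is essentially contained in \cite[\S5]{bcdd} and \cite[\S5]{aco}. We prove the second part because we need it for every component.

\begin{lem}\label{unsplit}
Let $V$ be a minimal family and let $F\subseteq X$ be closed.
\begin{enumerate}
\item $\N(\Locus(V)_F,X)\subseteq\N(F,X)+\R[V]$.
\item If $F$ is irreducible and $[V]\notin\N(F,X)$, then every component of $\Locus(V)_F$ meets $F$ and has dimension at least $\dim F+\iota-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) see \cite[Lemma 5.1]{aco}. Let $U\to V$ be the universal $\pr^1$-fibration and let $e_1,e_2\colon U\times_VU\to X$ be the two evaluations, so that $\Locus(V)_F=e_2(e_1^{-1}(F))$. Let $I$ be a component of $e_1^{-1}(F)$. Since $X$ is smooth,
\[
\dim I\geq\dim V+2+\dim F-n\geq\dim F+\iota-1.
\]
The set $e_2(I)$ is a union of curves of $V$ which meet $F$. Hence it meets $F$ and is not contained in $F$.

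It is enough to show that the fiber of $I\to e_2(I)$ over a point $y\notin F$ is finite. If it contained a curve $\Gamma$, there would be infinitely many curves of $V$ through $y$ meeting $e_1(\Gamma)$. As $V$ is unsplit, bend-and-break shows that $e_1(\Gamma)$ is not a point. It is then a curve in $F\cap\Locus(V)_y$, and its class is a positive multiple of $[V]$ by (1). This contradicts $[V]\notin\N(F,X)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let us first describe the argument. We construct a component of $\M_Z$ of the expected dimension, which contains combs with a fixed handle and with many free teeth sliding along it. The images of these combs in $P$ are parametrized by a product $T$ of projective spaces. The classes which are trivial on $Z$ give $r$ numerical relations, and Proposition \ref{stratum} turns them into a stratum of codimension $r$, on which the tail over $0$ carries all the missing classes. Since the image of this stratum meets the image of $T$, its general main component is free, and Lemma \ref{count} bounds the degree of the tail.

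\begin{lem}\label{family}
Let $Z\subseteq X$ be a subvariety of codimension $k$. Let $\gamma_1,\ldots,\gamma_\rho$ be classes of free rational curves forming a basis of $\N(X)$, let $m\geq1$, and set $T:=(\pr^m)^\rho$. Then there exist a class $\beta$, a morphism $G\to\M_Z$ as in subsection \ref{graphs}, and a morphism $\tau\colon T\to P$, such that:
\begin{enumerate}
\item $\dim G=e+n-k$, and $\pi$ is generically finite on $G$;
\item the points of $G$ having a tail lie in a simple normal crossing divisor;
\item $\tau^*h_x$ has multidegree $(x\cdot\gamma_1,\ldots,x\cdot\gamma_\rho)$;
\item $\tau(T)\subseteq\pi(G)$, and for general $u\in T$ there is a point of $G$ over $\tau(u)$ with no tail over $0$;
\item the main component of every point of $G$ over $\tau(T)$ meets $X_e$.
\end{enumerate}
\end{lem}

\begin{proof}
For every $i$, let $H_i$ be an irreducible component of the scheme of free morphisms $\pr^1\to X$ of class $\gamma_i$. By Lemma \ref{free}(2), evaluation at $0$ is a smooth morphism from $H_i$ onto an open subset $U_i\subseteq X$. Choose a smooth point $z$ of $Z$, and a very general point $y\in X$, which lies in every $U_i$ and in every $X_d$. By Lemma \ref{free}(3) there is a free morphism $f_0\colon\pr^1\to X$ with $f_0(0)=z$ and $f_0(1)=y$.

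The scheme
\[
\{(t,g)\in(\pr^1\smallsetminus\{0\})\times H_i\ |\ f_0(t)=g(0)\}
\]
is non-empty and smooth over $\pr^1$. Let $H_i'$ be one of its components; it dominates $\pr^1$. Let
\[
\Theta\subseteq(H_1')^m\times\cdots\times(H_\rho')^m
\]
be the open subset where the $m\rho$ points of $\pr^1$ are distinct. It is irreducible. A point of $\Theta$ gives a comb with handle $f_0$ and with $m$ teeth from each $H_i$. Marking the point $0$ of the handle, we obtain a morphism $\Theta\to\M_Z$, for a class $\beta\equiv(f_0)_*[\pr^1]+m\sum_i\gamma_i$.

Let $(C,p,f,q)$ be one of these combs. The bundle $(f,q)^*T_{X\times\pr^1}$ is globally generated on every component of the tree $C$. Therefore
\[
H^1\bigl(C,(f,q)^*T_{X\times\pr^1}(-p)\bigr)=0.
\]
Let $\mathfrak{M}_{0,1}$ be the smooth stack of one-pointed prestable curves of genus zero. The vanishing says that the morphism $\M\to\mathfrak{M}_{0,1}\times(X\times\pr^1)$, given by the source curve and by the evaluation, is smooth at the comb. In particular $\M$ has there the expected dimension $e+n+1$. Since $z$ is a smooth point of $Z$, the stack $\M_Z$ is smooth of dimension $e+n-k$ at the comb, and the stable maps without tails are dense in a neighborhood of it.

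It follows that the image of $\Theta$ lies in a single irreducible component $\M'$ of $\M_Z$. It has dimension $e+n-k$ and its general point has no tails. On the points without tails $\pi$ is injective. By \cite[Proposition 2.6]{vis} and resolution of singularities, there are a smooth projective variety $G$ and a generically finite surjective morphism $G\to\M'$ such that (2) holds. Then (1) holds as well.

Identify $\pr^m$ with $\pr(H^0(\pr^1,\ol(m)))$. We define the $j$-th component of $\tau(u_1,\ldots,u_\rho)$ to be the class of the linear map
\[
H^0(X,A_j)\ni\sigma\longmapsto u_1^{A_j\cdot\gamma_1}\cdots u_\rho^{A_j\cdot\gamma_\rho}\cdot f_0^*\sigma.
\]
This gives (3). By Lemma \ref{givental}, the image of a comb of $\Theta$ is $\tau(u_1,\ldots,u_\rho)$, where $u_i$ vanishes at the points where the teeth from $H_i$ are attached. The resulting morphism $\Theta\to T$ is dominant and $\pi(G)$ is closed, so (4) holds. Finally, a stable map with image in $\tau(T)$ has main component $f_0$, which passes through $y\in X_e$.
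\end{proof}

We prove Theorem \ref{main} in a slightly stronger form, which we will need for the case of equality.

\begin{thm}\label{strong}
Let $Z\subset X$ be a subvariety of codimension $k$, with $r:=\delta(Z)>0$. There is a subvariety $W\subseteq X$ such that a general point of $W$ lies on a connected curve $\Gamma$ with the following properties:
\begin{enumerate}
\item $\Gamma$ has rational components and meets $Z$;
\item $\N(X)=\N(Z,X)+\N(\Gamma,X)$;
\item $-K_X\cdot\Gamma+\codim W\leq k+r$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{free}(4) we can apply Lemma \ref{family}, and we do so with $m=r$. Let $\sum\Delta_i$ be the divisor in part (2) of that lemma. By Lemma \ref{boundary}(2) we have $B_x=\sum b_i(x)\Delta_i$, for some linear forms $b_i$.

The subspace $\N(Z,X)$ is defined over $\Q$, so its annihilator $L\subseteq\Nu(X)_\Q$ has dimension $r$. Let $x\in L$. Since $\ev(G)\subseteq Z$, we have $\ev^*x\equiv0$, and Lemma \ref{boundary}(1) gives
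\[
\pi^*h_x\equiv B_x.
\]
Moreover $\tau^*h_x\not\equiv0$ for $x\neq0$, because $\gamma_1,\ldots,\gamma_\rho$ span $\N(X)$. Let $G_r\subset G$ be the subvariety given by Proposition \ref{stratum}, and let $g\in G_r$ be a general point.

Suppose that $x\in L$ has degree zero on every component of the tail of $g$ over $0$; this is an empty condition if there is no such tail. By Lemma \ref{boundary}, applied to $x$ and to $-x$, the divisor $B_x$ is zero near $g$. Hence $b_i(x)=0$ whenever $G_r\subseteq\Delta_i$, and $x=0$ by Proposition \ref{stratum}(3). Since $r>0$, this shows that $g$ has a tail over $0$, and that its image $\Gamma\subseteq X$ satisfies (1) and (2).

By Proposition \ref{stratum}(2) and Lemma \ref{family}(5), we can apply Lemma \ref{count} to $G_r$. With $d$ and $W$ as in that lemma, and using Proposition \ref{stratum}(1), we get
\[
e+n-k-r=\dim G_r=\dim\pi(G_r)\leq e+n-d-\codim W.
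\]
As $-K_X\cdot\Gamma\leq d$, this proves (3). Finally, $\Gamma$ contains the image of $0$ under the main component of $g$, which is a general point of $W$.
\end{proof}

\section{Complements}

\begin{proof}[Proof of Theorem \ref{ineq}]
Set $k:=\codim Z>0$ and $r:=\delta(Z)$. If $r=0$, the inequality is strict and $\varphi$ cannot exist, so we assume $r>0$. In Theorem \ref{main} we have $s\geq r$. Hence $r\iota\leq k+r$, which is the required inequality. If $\varphi$ exists, then $k=\dim X-\dim Y=r(\iota-1)$.

Conversely, assume that $k=r(\iota-1)$. Then $\iota\geq2$. We construct $\varphi$ by induction on $r$.

\begin{nr}\label{step1}\textbf{There are a minimal family $V$ and a closed subset $Z'\subset X$, all of whose components have codimension at most $\iota-1$, such that $\Locus(V)_{Z'}=X$ and $[V]$ lies neither in $\N(Z,X)$ nor in $\N(Z',X)$.}

In Theorem \ref{strong} the curve $\Gamma$ has at least $r$ components, and $k+r=r\iota$. Thus $W=X$, and $\Gamma$ has exactly $r$ components. They have degree $\iota$, and their classes are linearly independent modulo $\N(Z,X)$. A general point of $X$ is therefore joined to $Z$ by a chain of curves of degree $\iota$, whose classes are independent modulo $\N(Z,X)$.

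There are finitely many minimal families and $X$ is irreducible. Hence there are minimal families $V_1,\ldots,V_s$, with classes independent modulo $\N(Z,X)$, such that the closed sets
\[
Z_0:=Z,\qquad Z_j:=\Locus(V_j)_{Z_{j-1}}\quad(j=1,\ldots,s)
\]
satisfy $Z_s=X$. By Lemma \ref{unsplit}(1),
\[
\N(Z_j,X)\subseteq\N(Z,X)+\R[V_1]+\cdots+\R[V_j].
\]
It follows that $s=r$ and that $[V_j]\notin\N(Z_{j-1},X)$. By Lemma \ref{unsplit}(2), every component of $Z_j$ has codimension at most $k-j(\iota-1)$. We take $V:=V_r$ and $Z':=Z_{r-1}$.
\end{nr}

\begin{nr}\label{step2}\textbf{For $y\in X$, set $F_0:=\{y\}$ and $F_{j+1}:=\Locus(V)_{F_j}$. Then $\dim F_j=\iota-1$ for every $j\geq1$.}

The curves of $V$ cover $X$, so the sets $F_j$ increase, and $\dim F_1\geq\iota-1$ by Lemma \ref{unsplit}(2). By Lemma \ref{unsplit}(1), the class of every curve in $F_{j+1}$ is a multiple of $[V]$. Hence $F_{j+1}\cap Z'$ is a finite set $\{z_1,\ldots,z_t\}$. Every point of $F_j$ lies on a curve of $V$ which meets $Z'$, so
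\[
F_j\subseteq\Locus(V)_{z_1}\cup\cdots\cup\Locus(V)_{z_t}.
\]
A component of $\Locus(V)_{z_i}$ contains $z_i$ and, for the same reason as above, meets $Z'$ in a finite set. Since $X$ is smooth and the components of $Z'$ have codimension at most $\iota-1$, it has dimension at most $\iota-1$.
\end{nr}

\begin{nr}\label{step3}\textbf{The class $[V]$ spans an extremal ray, whose contraction $\varphi_1\colon X\to Y_1$ is smooth with fiber $\pr^{\iota-1}$.}

We argue as in \cite{bcd}. By \cite[IV.4.16]{kol}, there is a proper morphism, defined on a dense open subset of $X$, whose fibers are the equivalence classes for chains of curves of $V$. A general fiber $F$ is smooth and connected. By \ref{step2} it has dimension $\iota-1$, and $F=\Locus(V)_y$ for every $y\in F$. Thus any two points of $F$ lie on a curve of $V$.

Let $Y_1$ be the normalization of the closure, in the Chow variety of $X$, of the set of general fibers. Let $\mathcal{U}\subseteq Y_1\times X$ be the support of the universal cycle. Since $V$ is proper, any two points of a cycle parametrized by $Y_1$ still lie on a curve of $V$. The cycles through a given point $y$ are therefore supported on $\Locus(V)_y$, which has dimension $\iota-1$. They have dimension $\iota-1$ and fixed degree, so there are finitely many of them, and only one if $y$ is general. Hence $\mathcal{U}\to X$ is finite and birational, and so it is an isomorphism.

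We obtain a contraction $\varphi_1\colon X\to Y_1$, all of whose fibers have dimension $\iota-1$. By Lemma \ref{unsplit}(1), it is the contraction of the ray $\R_{\geq0}[V]$, which has length $\iota$. By \cite[Theorem 1.3]{hn}, an equidimensional elementary contraction of fiber type from a manifold, with fibers of dimension $\iota-1$ and length $\iota$, is a smooth fibration in projective spaces. In particular $Y_1$ is smooth.
\end{nr}

\begin{nr}\textbf{Conclusion.}
Since $[V]\notin\N(Z,X)$, the morphism $\varphi_1$ is finite on $Z$. The subvariety $\varphi_1(Z)\subseteq Y_1$ has codimension $(r-1)(\iota-1)$, and $\delta(\varphi_1(Z))=r-1$. If $r=1$ we take $\varphi=\varphi_1$. Suppose that $r\geq2$.

Let $C\subseteq Y_1$ be a rational curve. The pull-back of $\varphi_1$ to its normalization is the projective bundle of quotients of $\ol\oplus\ol(a_1)\oplus\cdots\oplus\ol(a_{\iota-1})$, with $a_i\geq0$. As in \cite[Lemme 2.5]{bcdd}, computing the degree of the section given by $\ol$, we find
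\begin{equation}\label{base}
-K_{Y_1}\cdot C-\sum_ia_i\geq\iota.
\end{equation}
The cone of curves of $Y_1$ is the image of that of $X$, so it is spanned by finitely many rational curves. Hence $Y_1$ is Fano, with $\iota_{Y_1}\geq\iota$. The inequality of the theorem, applied to $\varphi_1(Z)$, shows that $\iota_{Y_1}=\iota$, and then it is an equality. By induction there is a smooth contraction $\psi\colon Y_1\to Y$, with fibers $(\pr^{\iota-1})^{r-1}$, which is finite and surjective on $\varphi_1(Z)$. Set $\varphi:=\psi\circ\varphi_1$.

A fiber of $\varphi$ is a smooth $\pr^{\iota-1}$-fibration over $(\pr^{\iota-1})^{r-1}$. The base has trivial Brauer group, so this fiber is the projectivization of a vector bundle $\mathcal{E}$. The lines in the factors of the base have degree $\iota$ in $Y_1$. By \eqref{base}, after a twist $\mathcal{E}$ is trivial on all of them. A vector bundle on a projective space which is trivial on every line is trivial \cite[Chapter I, Theorem 3.2.1]{oss}. Applying this to one factor at a time, we see that $\mathcal{E}$ is trivial. Hence the fibers of $\varphi$ are isomorphic to $(\pr^{\iota-1})^r$.
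\end{nr}
This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $F$ be a component of a fiber of a surjective morphism $X\to Y$. Then $\N(F,X)$ lies in the kernel of the surjection $\N(X)\to\N(Y)$, so $\delta(F)\geq\rho_Y$. By Theorem \ref{ineq}, $\codim F\geq\rho_Y(\iota-1)$. For a general fiber $\codim F=\dim Y$, and (1) follows.

If $F$ is a component of a non-trivial fiber of the contraction of $R$, then $\dim F\leq n-(\rho-1)(\iota-1)$ by (1). On the other hand $\dim F+\dim\Locus(R)\geq n+\ell(R)-1$ by \cite[Theorem 1.1]{wis91}. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Let $x$ be the class of $D$. We apply Lemma \ref{family} with $m=1$, choosing $\gamma_1$ such that $x\cdot\gamma_1<0$. The class $\ev^*x$ is nef, so $-B_x$ is $\pi$-nef by Lemma \ref{boundary}(1). Let $S\subset P$ be the set given by Lemma \ref{neg} for $B_x$.

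We claim that $S$ meets $\tau(T)$. If not, $B_x$ is effective in a neighborhood of $\pi^{-1}(\tau(T))$. Let $\Lambda=\pr^1\times\{u\}\subseteq T$, with $u$ general. Then $\tau^*h_x\cdot\Lambda=x\cdot\gamma_1<0$. By Lemmas \ref{family}(4) and \ref{boundary}(2), there is an irreducible curve $C\subseteq G$ which maps onto $\tau(\Lambda)$ and is not contained in $\Supp B_x$. This gives the contradiction
\[
0>\pi^*h_x\cdot C=\ev^*x\cdot C+B_x\cdot C\geq0.
\]

Thus there is a prime divisor $G'\subset G$, with negative coefficient in $B_x$, such that $\pi$ is generically finite on $G'$ and $\pi(G')$ meets $\tau(T)$. By Lemma \ref{boundary}, a general point of $G'$ has a tail over $0$, with a component on which $x$ is negative. By Lemma \ref{count}, the degree $d$ of this tail satisfies $e+n-k-1\leq e+n-d$. Its image in $X$ is the required curve.

If $k\leq\iota-2$ no such curve exists. Then every rational class which is nef on $Z$ is non-negative on all free curves. The same holds for real classes, by adding a small ample class, and the last statement follows by duality.
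\end{proof}

\begin{ex}
The bound of Theorem \ref{main} is optimal whenever $k\geq r$. Let $Y$ be a Fano manifold, and let
\[
X=\pr^{a_1}\times\cdots\times\pr^{a_r}\times Y,\qquad Z=\{pt\}\times Y,\qquad k=a_1+\cdots+a_r,
\]
with $a_i\geq1$. If some curves span $\N(X)$ modulo $\N(Z,X)$, then each projection $X\to\pr^{a_i}$ is non-constant on one of them. Their total degree is therefore at least $\sum(a_i+1)=k+r$.
\end{ex}

\begin{ex}
In contrast with Theorem \ref{mukai}, equality in Theorem \ref{ineq} does not imply that $X$ is a product. Let $b\geq a\geq2$, and let $X$ be the projective bundle of quotients of $\ol^{\oplus(a-1)}\oplus\ol(1)$ over $\pr^b$. This is the blow-up of $\pr^{a+b-1}$ along a linear subspace of dimension $a-2$, and it is Fano with $\iota_X=a$. The section $Z\cong\pr^b$ given by $\ol(1)$ has codimension $a-1$, and $\delta(Z)=1$.
\end{ex}

\begin{rmk}\label{one}
Among the curves of Theorem \ref{main}, choose $C_1,\ldots,C_r$ whose classes form a basis of $\N(X)/\N(Z,X)$. Then
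\[
\sum_{i=1}^r(-K_X\cdot C_i-1)\leq k,
\]
so at most $k$ of them have degree greater than one. Hence, on any Fano manifold, the curves of $Z$ together with the rational curves of degree one span a subspace of codimension at most $\codim Z$ in $\N(X)$.

The curves of degree one cannot be omitted. Let $X=S_1\times\cdots\times S_k$, where each $S_i$ is a del Pezzo surface with $\rho_{S_i}=9$, and let $Z$ be a product of $k$ irreducible curves, one in each factor. Then $\codim Z=k$ and $\delta(Z)=8k$. We do not know whether $\delta(Z)\leq8\codim Z$ holds for every subvariety of every Fano manifold.
\end{rmk}

\end{document}
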